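\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\Sg{\mathfrak{S}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Ternary equations with large coefficients]{Ternary equations in the primes with coefficients as large as the variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11P32, 11N36, 11A63}

\begin{abstract}
Let $a_1,a_2$ be coprime non-zero integers. We obtain the Hardy--Littlewood asymptotic for the number of primes $p_1,p_2\le P$ with $a_1p_1+a_2p_2+c$ prime, uniformly for $|a_1|,|a_2|\ll P$ and $|c|\ll(|a_1|+|a_2|)P$. At the top of this range, even square root cancellation on the minor arcs would not suffice. We need a zero-free region for Dirichlet $L$-functions. It is classical when $a_1a_2$ has a small squarefree kernel, and in general it follows from the zero-free half-plane of a recent OpenAI preprint.

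In particular, using classical inputs only, we show that infinitely many primes are the concatenation of two primes with the same number of decimal digits, and we count them asymptotically.

The proof has three parts: a Type I estimate from the large sieve, an inverse theorem for Type II sums, and a sieve of Duke--Friedlander--Iwaniec type. The inverse theorem comes from taking powers of an average of dilation operators.
\end{abstract}

\maketitle

\section{Introduction}

In 1937, Vinogradov \cite{vin} showed how to count the solutions of a linear equation in three primes. We are concerned with the equation
\begin{equation}\label{eq}
a_1p_1+a_2p_2+c=p_3,
\end{equation}
where $a_1,a_2$ are coprime non-zero integers and $a_1+a_2+c$ is odd. For $b=(b_1,b_2)$ write $\psi(b)\coloneqq a_1b_1+a_2b_2+c$. Let $\beta_p$ be $(1-1/p)^{-3}$ times the proportion of $b$ modulo $p$ with $p\nmid b_1b_2\psi(b)$. Explicitly,
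$$
\beta_p=\begin{cases}1+(p-1)^{-3}&\text{if }p\nmid a_1a_2c,\\ p/(p-1)&\text{if }p\mid a_1a_2\text{ and }p\mid c,\\ 1-(p-1)^{-2}&\text{otherwise.}\end{cases}
$$
The singular series $\Sg\coloneqq\prod_p\beta_p$ exceeds an absolute positive constant. Let $\Lambda'(n)$ be $\log n$ if $n$ is prime and zero otherwise. Vinogradov's method gives the following.

\begin{theorem}\label{vino}
Fix $a_1,a_2,c$ as above, with $a_1,a_2>0$. As $P\to\infty$,
$$\sum_{1\le b_1,b_2\le P}\Lambda'(b_1)\Lambda'(b_2)\Lambda'(\psi(b))=(\Sg+o(1))P^2.$$
\end{theorem}

Uniformity in the coefficients was first studied by Baker \cite{baker}, for the general equation $a_1p_1+a_2p_2+a_3p_3=c$. Put $A=\max|a_j|$. For coefficients of mixed sign, under the natural local conditions, Liu and Tsang \cite{lt} found a solution with $|a_j|p_j\ll |c|+A^B$ for an absolute constant $B$. Li \cite{li} obtained $B=38$, and Choi and Kumchev \cite{ck} did better for pairwise coprime coefficients. Under the generalized Riemann hypothesis, Choi, Liu and Tsang \cite{clt} reached any $B>4$.

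These works use the circle method, which cannot handle \eqref{eq} once the coefficients are as large as $P$. Indeed $p_3$ then has size $P^2$, and each integer is represented $O(1)$ times by $\psi$. Square root cancellation in all three exponential sums gives a minor arc bound of $P^{1/2}\cdot P^{1/2}\cdot P$, which is the size of the main term. Our main result reaches this range.

\begin{theorem}[Main theorem]\label{main}
Let $a_1,a_2,c$ be as above, let $P_1,P_2\ge1$, and put $X\coloneqq|a_1|P_1+|a_2|P_2$. Let these quantities vary so that $X\to\infty$ and
\begin{equation}\label{sizes}
|a_1|\ll P_2,\qquad |a_2|\ll P_1,\qquad P_1^{1/2}\ll P_2\ll P_1^2,\qquad |c|\ll X.
\end{equation}
Assume at least one of the following:
\begin{itemize}
\item[(i)] $\prod_{p\mid a_1a_2}p\le\log^{O(1)}X$;
\item[(ii)] there is a constant $\sigma_0<1$ such that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>\sigma_0$.
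\end{itemize}
Then for every convex set $K\subset[0,P_1]\times[0,P_2]$ on which $\psi\ge0$,
$$\sum_{b\in K\cap\Z^2}\Lambda'(b_1)\Lambda'(b_2)\Lambda'(\psi(b))=\Sg\,\bigl(\operatorname{vol}K+o(P_1P_2)\bigr).$$
\end{theorem}

Statement (ii) is a theorem of the recent preprint \cite{openai}. Granting that result, Theorem \ref{main} applies to all coefficients. We have not checked the preprint, so we keep (ii) as an explicit hypothesis. The alternatives (i) and (ii) enter only in Lemma \ref{primesum}.

The first two conditions in \eqref{sizes} say that the values of $\psi$ on the box have positive density. We prove nothing when they are sparse, or when $p_3$ also carries a large coefficient.

Our first application needs only case (i). The primes $23,37,53,73,113,\dots$ obtained by writing one prime after another form the sequence A105184 in \cite{oeis}. As far as we know, it had not been shown that this sequence is infinite.

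\begin{corollary}[Concatenations of primes]\label{concat}
Fix an even base $g$, and let $\pi_n$ be the number of primes with exactly $n$ digits. The number of primes that are the concatenation of two $n$-digit primes is
$$(1+o(1))\,\frac{g}{\phi(g)}\prod_{p\nmid g}\Bigl(1-\frac1{(p-1)^2}\Bigr)\cdot\frac{\pi_n^2}{2n\log g}.$$
\end{corollary}

\begin{proof}
Take $a_1=1$, $a_2=P_1=P_2=g^n$, $c=0$ and $K=[g^{n-1},g^n)^2$.
\end{proof}

The restriction on $g$ is needed, since in an odd base the concatenation of two odd primes is even.

The next application has two large coefficients. Ram\'irez Alfons\'in and Ska{\l}ba \cite{ras} conjectured that asymptotically half of the primes below the Frobenius number $a_1a_2-a_1-a_2$ are non-negative integer combinations of $a_1$ and $a_2$. This was proved by Ding, Zhai and Zhao \cite{dzz}. We can require both multipliers to be prime.

\begin{corollary}\label{frob}
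Assume \textup{(ii)}.
\begin{itemize}
\item[(a)] Let $1<a_1<a_2\le a_1^2$ be coprime and of opposite parity. As $a_1\to\infty$, the number of primes below $a_1a_2$ of the form $a_1p_1+a_2p_2$ is
$$(1+o(1))\frac{\Sg\,a_1a_2}{2\log a_1\log a_2\log(a_1a_2)}.$$
\item[(b)] If $a_1,a_2$ are not both negative, then \eqref{eq} has a solution with
$$|a_1|p_1,\ |a_2|p_2,\ p_3\ll|c|+\max(|a_1|,|a_2|)^2.$$
\end{itemize}
\end{corollary}

\begin{proof}
For (a), take $c=0$, $P_1=a_2$ and $P_2=a_1$, and let $K$ be the triangle where $\psi<a_1a_2$. On $K\cap\Z^2$ the map $\psi$ is injective. To remove the weights, discard trivially the points with $b_i\le P_i/\log^4X$ for some $i$. For (b), take $P_i=C(|c|+\max(a_1^2,a_2^2))/|a_i|$ with $C$ a large constant. Then \eqref{sizes} holds, and $\psi\ge0$ on at least an eighth of the box.
\end{proof}

Thus Baker's problem for \eqref{eq} has the exponent $2$.

Let us outline the proof. We sieve the variable $p_3$, and regard the conditions on $p_1,p_2$ as arbitrary weights. The closest precedent is the work of Green and Sawhney \cite{gs} on primes of the form $p^2+nq^2$. As they do, we use the sieve of Duke, Friedlander and Iwaniec \cite{dfi}, together with an upper bound sieve for a few boundary terms. This requires Type I information nearly up to $X^{1/2}$ and Type II information nearly up to $X^{1/3}$.

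The new ingredient is the Type II estimate. In \cite{gs}, multiplication in a quadratic field mixes the two coordinates, and the Cauchy--Schwarz inequality leads to Gowers norms. No such mixing is available here. Instead, one weight is periodic, as the low digits are in the work of Mauduit and Rivat \cite{mr}. This lets us write the bilinear sum as an average of twisted dilations acting on the other weight. A power of this operator produces many nearly equal dilations whose twists have different periods. By the geometry of numbers, those twists can share only a few frequencies. Passing from many local structures to a global one is in the spirit of the concatenation theorems of Tao and Ziegler \cite{tz}, although we do not use them. Finally we apply the resulting inverse theorem to a dual function, a device used by Peluse and Prendiville \cite{pp}.

\subsection{Notation}

Quantities may depend on $X$ unless they are called fixed. Since our statements hold for every such dependence, they are uniform in the data. Put $\ell\coloneqq\log X$. Besides the usual symbols $O,o,\ll,\asymp$, we write $Y\lesssim Z$ or $Z\gtrsim Y$ for $Y\ll\ell^{O(1)}Z$.

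We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\Z$, $\E$ for an average, and $*$ for Dirichlet convolution. The letter $p$ denotes an element of the set $\PP$ of primes. A function is \emph{$1$-bounded} if its modulus is at most $1$.

\section{A cut norm and a Type I estimate}\label{cut-sec}

Until Section \ref{count-sec} we work with the following parameters.
\begin{itemize}
\item The quantities $a_1,a_2,c,P_1,P_2$ are as in Theorem \ref{main}, except that we only require $X\asymp|a_1|P_1+|a_2|P_2$. Thus $X\ll P_1P_2$, $P_i\gg X^{1/3}$ and $|a_1a_2|\ll X$.
\item The box $\Omega=I_1\times I_2\subset\Z^2$ has $|I_i|\asymp P_i$ and $\psi(\Omega)\subset[X,2X]$.
\item The number $0<\eps<1/100$ is fixed. Implied constants may depend on it unless we say otherwise.
\item We set $T\coloneqq\exp(\log^2\ell)$, $w\coloneqq\exp(\ell^{9/10})$ and $z\coloneqq X^{1/10}$.
\end{itemize}
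Each of $\ell,T,w,z$ eventually exceeds any fixed power of the one before.

Let $W\coloneqq|a_1a_2|\prod_{p<w}p$. An integer is \emph{rough} if it is coprime to $W$. Our model for $\Lambda'$ is
$$\rho(r)\coloneqq\frac{W}{\phi(W)}1_{(r,W)=1}\ll\ell.$$
For a function $f$ on the positive integers, define the cut norm
$$\|f\|_\Box\coloneqq\sup_{u,v}\bigl|\E_{b\in\Omega}f(\psi(b))u(b_1)v(b_2)\bigr|,$$
where $u,v$ are $1$-bounded. When estimating this norm we may reflect $I_1$ and $I_2$, and so assume that $a_1,a_2>0$. An integer has
$$O\bigl(1+\min(P_1/a_2,P_2/a_1)\bigr)=O(P_1P_2/X)$$
preimages in $\Omega$ under $\psi$. Hence
\begin{equation}\label{l1}
\|f\|_\Box\ll\frac1X\sum_{X\le r\le2X}|f(r)|.
\end{equation}

We recall the fundamental lemma of the sieve \cite[Lemma 6.3]{ik}. For any set $\mathcal S$ of primes below $w$, there are $1$-bounded weights $\lambda^\pm_k$, supported on squarefree products $k\le X^{\eps/2}$ of primes in $\mathcal S$, with two properties. The functions $\theta^\pm(r)=\sum_{k\mid r}\lambda_k^\pm$ bound from above and below the indicator that $r$ has no prime factor in $\mathcal S$. Also
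\begin{equation}\label{fl}
\sum_k\frac{\lambda_k^\pm}{k}=(1+O(T^{-20}))\prod_{p\in\mathcal S}\Bigl(1-\frac1p\Bigr).
\end{equation}
Only $O(\ell)$ primes $p\ge w$ divide $W$. It follows that $\rho$ has mean $1+O(T^{-10})$ on every interval of length at least $X^{1/4}$.

Fix a smooth even function $\omega_0\ge0$ of integral $1$ supported in $[-1,1]$, and put $\omega(t)=T^2\omega_0(T^2t)$. Define
$$\Psi_f(x)\coloneqq\sum_s\frac{f(s)}s\,\omega\Bigl(\log\frac sx\Bigr),\qquad f^\flat\coloneqq\rho\,\Psi_f.$$
So $\Psi_f(x)$ is a local mean of $f$ near $x$. By partial summation,
\begin{equation}\label{psirho}
\Psi_\rho(x)=1+O(1/T)\qquad(x\ge X^{1/2}).
\end{equation}
Directly from the definition,
\begin{equation}\label{psiconv}
\Psi_{\alpha*\beta}(x)=\sum_n\frac{\beta(n)}n\Psi_\alpha(x/n).
\end{equation}

\begin{definition}
A function $f$ is \emph{negligible} if $\|f\|_\Box\ll_A\ell^{-A}$ for every fixed $A$. It is \emph{regular} if $f-f^\flat$ is negligible.
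\end{definition}

Both classes are closed under sums of $\ell^{O(1)}$ terms. From \eqref{l1} we also get
\begin{equation}\label{l1flat}
\|f-f^\flat\|_\Box\ll\frac{\ell}X\sum_{r\le3X}|f(r)|.
\end{equation}

\begin{proposition}[Type I estimate]\label{typeI}
Let $|\gamma|\lesssim1$, with $\gamma$ supported on rough $d\le X^{1/2-\eps}$. Suppose that $|\Psi(x)|\lesssim1$ and $|x\Psi'(x)|\lesssim T^2$ for $x\ge X^{1/2}$. Then
$$f(r)\coloneqq\rho(r)\sum_d\gamma(d)\Bigl(1_{d\mid r}-\frac1d\Bigr)\Psi(r/d)$$
is negligible. In particular, $\gamma*\rho$ is regular.
\end{proposition}

\begin{proof}
First let $\Psi=1$. We show that $\|f\|_\Box\ll T^{-10}$. The condition $(\psi(b),a_2)=1$ depends only on $b_1$, and $(\psi(b),a_1)=1$ depends only on $b_2$. Both can be absorbed into $u$ and $v$. What remains of $\rho$ is a constant $O(\ell)$ times the indicator of having no prime factor in $\mathcal S=\{p<w:p\nmid a_1a_2\}$.

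Replace this indicator by $\theta^+$. Since $\theta^\pm(dm)=\theta^\pm(m)$ for rough $d$, \eqref{l1} and \eqref{fl} show that the cost is
$$\lesssim\sum_{d\le X^{1/2-\eps}}\bigl(T^{-20}/d+X^{\eps/2-1}\bigr)\lesssim T^{-20}.$$
Next,
$$\theta^+(r)\Bigl(1_{d\mid r}-\frac1d\Bigr)=\sum_k\frac{\lambda_k^+}{dk}\sum_{\substack{h\bmod dk\\ d\nmid h}}e\Bigl(\frac{hr}{dk}\Bigr).$$
Sum this against $\gamma(d)$ and reduce the fractions. Each denominator $q$ that occurs is coprime to $a_1a_2$ and lies in $[w,X^{1/2-\eps/2}]$. The coefficient of $e(hr/q)$ is $\lesssim1/q$.

For $Q\le q<2Q$ and $(h,q)=1$, the points $a_ih/q$ are $\gg Q^{-2}$ apart modulo $1$. By the Cauchy--Schwarz inequality and the large sieve, this range of $q$ contributes
$$\lesssim\frac1Q\Bigl(1+\frac{Q^2}{P_1}\Bigr)^{1/2}\Bigl(1+\frac{Q^2}{P_2}\Bigr)^{1/2}\ll\frac1Q+X^{-1/6}+\frac Q{X^{1/2}}.$$
Summing over dyadic $Q$ gives the required bound.

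For general $\Psi$, divide $\Omega$ into $O(T^6)$ boxes on which $\psi$ varies by $O(X/T^3)$. On each box, replace $\Psi(\psi(b)/d)$ by its value at one point. By \eqref{l1} the total error is $\lesssim1/T$. By the previous case, each box contributes $O(T^{-10})$.

The last assertion follows from the case $\Psi=1$, together with \eqref{psirho} and \eqref{psiconv}.
\end{proof}

\section{An inverse theorem for bilinear sums}\label{inv-sec}

We first cut $\Omega$ into pieces on which $\psi$ is injective. By symmetry we may suppose that $a_2P_2\ge a_1P_1$. Then $X\asymp a_2P_2$, and $a_2\ll X^{2/3}$ by \eqref{sizes}.

Let $p_0\ll\ell$ be the least prime not dividing $a_1$. If $a_2>X^{1/3}$, put $L=a_2$. Otherwise let $L$ be the largest number $a_2p_0^i\le X^{1/3}$. Set
$$q\coloneqq a_1,\qquad H\coloneqq X/L,\qquad J\coloneqq H/q.$$
Then $(L,q)=1$, $L\ll P_1$ and
\begin{equation}\label{LH}
X^{1/3}\lesssim L,H\lesssim X^{2/3},\qquad J\gg1.
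\end{equation}
Split $I_1$ into intervals of length at most $L$, and $I_2$ into residue classes modulo $L/a_2$. This gives $O(P_1/a_2)=O(|\Omega|/X)$ pieces. On each piece $\psi$ takes the form
\begin{equation}\label{piece}
r=qa+Lb+c'\qquad(0\le a<L,\ b\in\Z).
\end{equation}
Here $a$ is determined by $r$ modulo $L$. So the first weight becomes an $L$-periodic function of $r$. The second weight depends on $r$ modulo $q$, and on $r/X$ to a precision of about $1/J$.

This leads us to the ring $G\coloneqq\R\times\Z/q\Z$ and the map $\iota(r)\coloneqq(r/X,r\bmod q)$. For $k\ge1$ let
$$G_k^\times\coloneqq\R_{>0}\times(\Z/kq\Z)^\times.$$
We give this group the Haar measure $dy/y$ times the uniform probability measure. Functions on $G_1^\times$ are pulled back to $G_k^\times$, and are extended by zero to $G$. Fix an integer $\bar L$ with $L\bar L\equiv1\pmod q$. For $y\in\R$ and $s\in\Z/kq\Z$ put
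$$\varphi_{h,k}(y,s)\coloneqq e\Bigl(\frac hk\Bigl(Jy-\frac{\bar Ls}q\Bigr)\Bigr).$$
Since $J/X=1/(Lq)$, the function $r\mapsto\varphi_{h,k}(r/X,r)$ has period $kL$.

Call $N$ \emph{admissible} if
$$X^\eps/2\le N\le X^{1/3-\eps}\quad\text{and}\quad N\notin(H^{1/2}X^{-\eps},H^{1/2}X^\eps).$$
For such $N$ there is an integer $j=O(1)$ for which $R=N^j$ satisfies
\begin{equation}\label{R}
H^{1/2}X^\eps\le R\ll HX^{-\eps}.
\end{equation}
Indeed, if $N\ge H^{1/2}X^\eps$ we take $j=1$. Otherwise we take the largest $j$ with $N^j\le HX^{-\eps}$. Then $j\ge2$, so $R\ge(HX^{-\eps})^{2/3}\ge H^{1/2}X^\eps$.

This section is devoted to the following result.

\begin{theorem}[Inverse theorem]\label{inverse}
Let $N$ be admissible and $MN\asymp X$. Let $\alpha,\beta$ be $1$-bounded, and supported on rough integers $m\asymp M$ and $n\in(N,2N]$ respectively. Let $u$ be $1$-bounded and $L$-periodic. Let $V\colon G_1^\times\to\C$ be $1$-bounded and supported on $y\asymp1$, with $V(\cdot,s)$ of total variation $\lesssim J$ for each $s$. Suppose that
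\begin{equation}\label{large}
\Bigl|\sum_{m,n}\alpha(m)\beta(n)u(mn)V(\iota(mn))\Bigr|\gtrsim X.
\end{equation}
Then there are integers $k\ge1$ and $h$ with $k,|h|\lesssim1$, a character $\chi$ modulo $kq$, and a real number $\tau$ with $|\tau|\lesssim J$, such that
$$\Bigl|\int_{G_k^\times}V(y,s)\overline{\varphi_{h,k}(y,s)}\,y^{i\tau}\chi(s)\Bigr|\gtrsim1.$$
\end{theorem}

We need a lemma saying that two Bohr sets have a large intersection only if their frequencies are related.

\begin{lemma}[Overlapping Bohr sets]\label{bohr}
Let $R$ satisfy \eqref{R}, and put $Z=R^2/H$. Let $1\lesssim\kappa\le1$ and $\sigma,\theta\in\R$. Suppose that $\Gamma\subset\Z^2$ spans $\R^2$, that $|\Gamma|\ge\kappa Z$, and that every $(d,d_1)\in\Gamma$ satisfies
$$|d|\ll R,\qquad|d_1-\sigma d|\ll R/H,\qquad\|\theta d\|\le R/(\kappa H).$$
Then there are integers $k,h,h'$ with
$$1\le k\ll\kappa^{-1},\qquad|h|\ll\kappa^{-2},\qquad|k\theta-h\sigma-h'|\ll\kappa^{-2}/H.$$
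\end{lemma}

\begin{proof}
We use a standard fact from the geometry of numbers \cite[Chapter 3]{tv}. If the points of a lattice in a symmetric convex body span the whole space, then their number is at most the volume divided by the covolume, times a dimensional constant.

Let $d_2$ be the integer nearest to $\theta d$. The triples $(d,d_1,d_2)$ lie in a symmetric convex body of volume $O(ZR/(\kappa H))=o(\kappa Z)$. So they do not span $\R^3$. Hence they all satisfy a relation $kd_2=hd_1+h'd$ with $\gcd(k,h,h')=1$. As $\Gamma$ spans $\R^2$, we may take $k\ge1$.

It follows that $\Gamma$ lies in a sublattice of $\Z^2$ of index $k$. Put $\delta=h\sigma+h'-k\theta$, so that
$$h(d_1-\sigma d)+\delta d=k(d_2-\theta d).$$
In the coordinates $s=d/R$ and $t=(d_1-\sigma d)H/R$, the points of $\Gamma$ therefore satisfy $|s|,|t|\ll1$ and $|ht+\delta Hs|\le k/\kappa$. Applying the same fact in the plane gives
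$$\kappa Z\ll\frac Zk\min\Bigl(1,\frac{k}{\kappa\max(|h|,|\delta|H)}\Bigr).$$
All three bounds follow.
\end{proof}

We now prove Theorem \ref{inverse}.

\subsection{An average of dilations}

For $x=(y,s)\in G$, let $[x]$ be the integer $m\equiv s\pmod q$ with $m\le Xy<m+q$. The function $B_n(x)\coloneqq\beta(n)u(n[x])$ is invariant under translation by $\iota(L)$. Define an operator on $L^2(G_1^\times)$ by
$$Uf(x)\coloneqq\E_{N<n\le2N}B_n(x)f(nx).$$
Only those $n$ coprime to $q$ contribute, and dilation by such an $n$ is unitary. So $\|U\|\le1$.

As $x$ runs over the cell $\{[x]=m\}$, the point $nx$ runs over a segment starting at $\iota(mn)$. For a given $n$ these segments are disjoint. We may therefore replace $V(\iota(mn))$ in \eqref{large} by the mean of $V(nx)$ over the cell, at a total cost $\lesssim NqJ=XN/L\lesssim X^{1-\eps}$. Each cell has Haar measure $\gg1/M$, and their union has measure $O(1)$. So \eqref{large} gives $\|UV\|_2\gtrsim1$.

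Take $j$ and $R=N^j$ as in \eqref{R}, and put $Z=R^2/H\ge X^{2\eps}$. The operator $U^*U$ is positive and $\|V\|_2\ll1$. H\"older's inequality for the spectral measure of $V$ thus yields
\begin{equation}\label{power}
\langle(U^*U)^jV,V\rangle\gtrsim1.
\end{equation}
Now
$$U^*Uf(x)=\E_{n,n'}(\overline{B_n}B_{n'})(x/n)\,f(xn'/n).$$
So $(U^*U)^jV(x)$ is an average of terms $\Phi(x)V(xd'/d)$, where $d=n_1\cdots n_j$, $d'=n_1'\cdots n_j'$ and
$$\Phi(x)=\prod_{i=1}^j(\overline{B_{n_i}}B_{n_i'})\Bigl(x\,\frac{n_1'\cdots n_{i-1}'}{n_1\cdots n_i}\Bigr).$$
All we retain about $\Phi$ is that it is $1$-bounded and invariant under translation by $\iota(dL)$. For $\lambda=(\lambda_1,\lambda_2)\in G_1^\times$ put
$$E(d,\lambda)\coloneqq\sup_\Phi\Bigl|\int_{G_1^\times}V(\lambda x)\overline{V(x)}\Phi(x)\Bigr|,$$
the supremum being over all such functions $\Phi$ on $G$. The $j$-fold divisor function has mean square $\lesssim1$. Hence \eqref{power} and the Cauchy--Schwarz inequality give
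\begin{equation}\label{dd}
\sum_{d,d'}E(d,d'/d)^2\gtrsim R^2.
\end{equation}
Here and below $d,d'\in(R,2^jR]$ are coprime to $q$, and $d'/d$ is taken in both coordinates.

\subsection{Grouping nearby dilations}

By the bound on the variation of $V$, moving $\lambda_1\asymp1$ by at most $\eta/J$ changes $E(d,\lambda)$ by $\lesssim\eta$. Take $\eta=\ell^{-C}$ with $C$ large and fixed. Let $\Gamma(\lambda)$ be the set of pairs $(d,d')$ with
$$d'\equiv\lambda_2d\pmod q,\qquad|d'/d-\lambda_1|\le\eta/J.$$
For a given pair, the set of such $\lambda$ has measure $\asymp\eta/(J\phi(q))$, which is $1/H$ up to powers of $\ell$. So \eqref{dd} implies
\begin{equation}\label{grouped}
\int\sum_{(d,d')\in\Gamma(\lambda)}E(d,\lambda)^2\,d\lambda\gtrsim Z.
\end{equation}
All integrals in $\lambda$ are restricted to $\lambda_1\asymp1$.

Suppose that $(d,d')$ and $(\tilde d,\tilde d')$ lie in the same set $\Gamma(\lambda)$. Then $d'\tilde d-\tilde d'd$ is a multiple of $q$ of size $O(R^2/J)$, so it takes $O(Z)$ values. By the Cauchy--Schwarz inequality and the mean square of the divisor function, each value arises from $\lesssim R^2$ quadruples. Therefore
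\begin{equation}\label{second}
\int|\Gamma(\lambda)|^2\,d\lambda\lesssim Z^2.
\end{equation}

We next use additive Fourier analysis on $G$, with the measure $dy$ times the uniform probability measure. The integral defining $E(d,\lambda)$ equals $\int_GF_\lambda\Phi$, where
$$F_\lambda(x)\coloneqq\frac{q}{\phi(q)y}V(\lambda x)\overline{V(x)}.$$
For $\xi=(\xi_1,\xi_2)\in\R\times\Z/q\Z$ put
$$\widehat F_\lambda(\xi)\coloneqq\int_GF_\lambda(y,s)\,e(-\xi_1y-\xi_2s/q),\qquad\theta(\xi)\coloneqq\frac{\xi_1}H+\frac{L\xi_2}q.$$
Let $\mu_\lambda$ have density $|\widehat F_\lambda|^2$ with respect to Lebesgue measure times counting measure. By Plancherel's theorem its mass is $\lesssim1$.

The variation bound gives $\|F_\lambda(\cdot+(t,0))-F_\lambda\|_2^2\lesssim J|t|$. Averaging over $0\le t\le\kappa/J$, we deduce that
\begin{equation}\label{tail}
\mu_\lambda\{|\xi_1|>J/\kappa\}\lesssim\kappa\qquad(0<\kappa\le1).
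\end{equation}

Since $\Phi$ is periodic, we may replace $F_\lambda$ by the average of its translates by $t\,\iota(dL)$, for integers $1\le t\le H/R$. This average is supported on $|y|\ll1$. The Cauchy--Schwarz inequality and Plancherel's theorem now give
\begin{equation}\label{fejer}
E(d,\lambda)^2\ll\int\min\Bigl(1,\frac{R}{H\|d\theta(\xi)\|}\Bigr)^2d\mu_\lambda(\xi).
\end{equation}

Let $\Xi_\lambda$ be the set of $\xi$ with $|\xi_1|\le J/\kappa$ such that at least $\kappa Z$ pairs in $\Gamma(\lambda)$ have $\|d\theta(\xi)\|\le R/(\kappa H)$. Insert \eqref{fejer} into \eqref{grouped}. By \eqref{tail} and \eqref{second}, the frequencies outside $\Xi_\lambda$ contribute
$$\lesssim\kappa\int(|\Gamma(\lambda)|+Z)\,d\lambda\lesssim\kappa Z,$$
with implied exponents independent of $\kappa$. We take $\kappa=\ell^{-C'}$, with $C'$ fixed and so large that this can be discarded. Applying the Cauchy--Schwarz inequality and \eqref{second} to what remains, we obtain
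\begin{equation}\label{resonant}
\int\mu_\lambda(\Xi_\lambda)\,d\lambda\gtrsim1.
\end{equation}

\subsection{Locating the frequencies}

Suppose first that $\Gamma(\lambda)$ has at least $\kappa Z$ points on a line through the origin. They are multiples of a primitive vector $(d_0,d_0')$ of size $O(R/(\kappa Z))$, whose entries are coprime to $q$. This vector determines $\lambda_2$, and it determines $\lambda_1$ to within $\eta/J$. Such $\lambda$ therefore form a set of measure
$$\lesssim\frac{R^2}{\kappa^2Z^2H}\lesssim X^{-2\eps}.$$
We remove them from \eqref{resonant}.

Take any other $\lambda$, and let $\xi\in\Xi_\lambda$. Represent $\lambda_2$ and $\xi_2$ by integers. For $(d,d')\in\Gamma(\lambda)$ write $d'=\lambda_2d+qd_1$. Then $|d_1-\sigma d|\ll R/H$, where $\sigma=(\lambda_1-\lambda_2)/q$. So Lemma \ref{bohr} applies with $\theta=\theta(\xi)$. Multiply its conclusion by $H$, and set $h''=h'q-h\lambda_2-kL\xi_2$. We find
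\begin{equation}\label{located}
k\xi_1=J(h\lambda_1+h'')+O(\kappa^{-2}),\qquad k\xi_2\equiv-\bar L(h\lambda_2+h'')\pmod q.
\end{equation}
Since $|\xi_1|\le J/\kappa$ and $J\gg1$, the first relation shows that $|h''|\ll\kappa^{-2}$.

For each $k$, choose a lift of every unit $\lambda_2$ modulo $q$ to a unit modulo $kq$. With this lift, the congruence in \eqref{located} becomes
$$k\xi_2\equiv-\bar L(h\lambda_2+h'')+t_0q\pmod{kq}$$
for some $0\le t_0<k$. Hence for $x=(y,s)\in G_k^\times$,
$$e(\xi_1y+\xi_2s/q)=\varphi_{h,k}(\lambda x)\cdot\varphi_{h'',k}(x)\,e(t_0s/k+\vartheta y),$$
where $\vartheta=\xi_1-J(h\lambda_1+h'')/k$ satisfies $|\vartheta|\lesssim1$.

There are $\lesssim1$ choices of $(k,h,h'',t_0)$. By \eqref{resonant} and the pigeonhole principle, we can choose these and $\vartheta$ independently of $\lambda$. Extending the integral in $\lambda$ by positivity, we get
$$\int_{G_k^\times}\Bigl|\int_{G_k^\times}V_1(\lambda x)\overline{V_2(x)}\,dx\Bigr|^2d\lambda\gtrsim1,$$
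where $V_1=V\overline{\varphi_{h,k}}$ and $|V_2|=|V|$.

The inner integral is a convolution on $G_k^\times$, and $\|V_2\|_2\ll1$. By Plancherel's theorem on this group, $V_1$ has correlation $\gtrsim1$ with some character $y^{i\tau}\chi(s)$. Integration by parts bounds the same correlation by $\ell^{O(1)}J/|\tau|$, so $|\tau|\lesssim J$. This proves Theorem \ref{inverse}.

\section{The Type II estimate}\label{II-sec}

Theorem \ref{inverse} reduces Type II sums to character sums, which we now estimate.

\begin{lemma}\label{primesum}
Let $\chi$ be a character modulo $kqL$ with $k\lesssim1$. Let $|\tau|\le X^2$ and $w/2\le y\le X$. If $\chi$ is non-principal or $|\tau|\ge T$, then
$$\sum_{p\le y}\chi(p)p^{i\tau}\ll y/T.$$
\end{lemma}

\begin{proof}
We claim that $L(s,\chi)\ne0$ for $\operatorname{Re}s\ge1-2\ell^{-4/5}$ and $|\operatorname{Im}s|\le X^3$. This is clear in case (ii).

In case (i) we use the following theorem of Iwaniec \cite[Theorem 2]{iw}, with the Vinogradov--Korobov region for principal $\chi$. Let the modulus be $Q$, with squarefree kernel $Q_0$, and put $\mathcal L=\log(Q(|\operatorname{Im}s|+3))$. Then for an absolute $c_0>0$ there is no zero with
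$$\operatorname{Re}s>1-\frac{c_0}{\log Q_0+(\mathcal L\log2\mathcal L)^{3/4}},$$
except possibly a real zero of a real character. In our case $Q\lesssim X$ and $Q_0\lesssim1$. A real character modulo $Q$ has conductor at most $4Q_0$, so Siegel's theorem keeps the exceptional zero out of our region. This proves the claim.

It follows that $L'/L(s,\chi)\ll\ell^2$ when $\operatorname{Re}s\ge1-\ell^{-4/5}$, $|\operatorname{Im}s|\le2X^2$ and $|s-1|\ge\ell^{-4/5}$. Apply Perron's formula, truncated at height $\asymp T^2$, and move the contour to $\operatorname{Re}s=1-\ell^{-4/5}$. For $w^{1/2}\le y\le X$ this gives
$$\sum_{n\le y}\Lambda(n)\chi(n)n^{i\tau}=1_{\chi\text{ principal}}\frac{y^{1+i\tau}}{1+i\tau}+O(\ell^{O(1)}y/T^2).$$
Partial summation completes the proof.
\end{proof}

A sequence $\beta$ supported on $(N,2N]$ is \emph{oscillatory} if
$$\Bigl|\sum_n\beta(n)\chi(n)n^{i\tau}\Bigr|\lesssim N/T$$
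for all pairs $(\chi,\tau)$ covered by Lemma \ref{primesum}.

\begin{proposition}[Type II estimate]\label{typeII}
Let $N$ be admissible and $MN\asymp X$. Let $|\alpha|,|\beta|\lesssim1$, with $\alpha,\beta$ supported on the rough integers in $(M,2M]$ and $(N,2N]$ respectively. If $\beta$ is oscillatory, then $\alpha*\beta$ is regular.
\end{proposition}

\begin{proof}
By \eqref{psiconv} and Proposition \ref{typeI}, with $\gamma=\beta$ and $\Psi=\Psi_\alpha$, the function $\alpha^\flat*\beta-(\alpha*\beta)^\flat$ is negligible. It remains to show that $f\coloneqq\alpha_0*\beta$ is negligible, where $\alpha_0\coloneqq\alpha-\alpha^\flat$. Dividing by a power of $\ell$, we may take $\alpha_0$ and $\beta$ to be $1$-bounded.

In the definition of $\alpha^\flat(m)$, only terms with $s=m(1+O(T^{-2}))$ occur. Interchanging the sums and using \eqref{psirho}, we get
\begin{equation}\label{lowfreq}
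\sum_m\alpha_0(m)m^{i\tau}\ll\ell^{O(1)}M/T\qquad(|\tau|\le T).
\end{equation}
Also, every $n$ in the support of $\beta$ is coprime to $q$. So for any progression $\mathcal A$ of common difference $q$,
\begin{equation}\label{short}
\sum_{r\in\mathcal A}|f(r)|\ll|\mathcal A|+N.
\end{equation}

Suppose for contradiction that $\|f\|_\Box\gtrsim1$ along a sequence of $X$. Passing to one of the pieces \eqref{piece}, we find a $1$-bounded $L$-periodic function $u$ with
\begin{equation}\label{blocks}
\sum_{b\in\Z}\Bigl|\sum_{0\le a<L}(fu)(qa+Lb+c')\Bigr|\gtrsim X.
\end{equation}
Only $O(H)$ values of $b$ contribute. Let $\eta=\ell^{-C}$ with $C$ large and fixed, and define the dual function
$$D(y,s)\coloneqq\frac1{\eta L}\sum_{\substack{r\equiv s\ (\mathrm{mod}\ q)\\ r\le Xy\le r\exp(\eta/J)}}f(r)u(r)$$
on $G_1^\times$. It is supported on $y\asymp1$. By \eqref{short} it is $O(1)$, and its variation in $y$ is $O(J/\eta)$.

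The inner sum in \eqref{blocks} runs over the $r$ in one class $s$ modulo $q$ with $r/X$ in an interval $I$ of length $1/J$. For a given $s$ these intervals are disjoint. By \eqref{short} the inner sum equals
$$LJ\int_ID(y,s)\,\frac{dy}y+O(\eta L).$$
Summing over $b$, we get $\|D\|_1\gtrsim1$ if $C$ is large, and hence $\|D\|_2\gtrsim1$. Expanding one copy of $D$ gives
$$\|D\|_2^2=\frac{q}{\phi(q)X}\,\E_{t\in[0,\eta/J]}\sum_rf(r)u(r)\overline{D(\exp(t)r/X,r)}.$$
So for some $t$, Theorem \ref{inverse} applies to a constant multiple of $V(y,s)=\overline{D(\exp(t)y,s)}$.

Insert the definition of $D$ into the conclusion of that theorem, take complex conjugates, and rename $\chi$ and $\tau$. The classes $s$ modulo $kq$ lying above $r$ modulo $q$ are $r+t_0q$ with $0\le t_0<k$. We deduce that, for some such $t_0$ and some $|t'|\le\eta/J$,
$$\Bigl|\sum_rf(r)u(r)\,\varphi_{h,k}\bigl(\exp(t')r/X,\,r+t_0q\bigr)\chi(r+t_0q)\,r^{i\tau}\Bigr|\gtrsim X.$$

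We simplify the last three factors. As $r$ is rough, it has an inverse $\bar r$ modulo $kq$. Then $\chi(r+t_0q)=\chi(r)\chi(1+t_0q\bar r)$, and the second factor depends only on $r$ modulo $k$. The factor involving $\varphi_{h,k}$ is a $kL$-periodic function times $e(\zeta r/X)$, with $|\zeta|\lesssim1$. By Mellin inversion of a smooth truncation,
$$e(\zeta y)=\int g(t)y^{it}\,dt\quad(y\asymp1),\qquad|g(t)|\lesssim(1+|t|)^{-2}.$$
Hence there are a $1$-bounded $kL$-periodic function $\tilde u$ and a new real number $|\tau|\le X^2$ such that
\begin{equation}\label{structured}
\Bigl|\sum_rf(r)\tilde u(r)\chi(r)r^{i\tau}\Bigr|\gtrsim X.
\end{equation}

On the units modulo $kL$, expand $\tilde u=\sum_{\chi'}c_{\chi'}\chi'$, with $\sum|c_{\chi'}|^2\le1$. The sum in \eqref{structured} becomes $\sum_{\chi'}c_{\chi'}A_{\chi'}B_{\chi'}$, where
$$A_{\chi'}=\sum_m\alpha_0(m)\chi\chi'(m)m^{i\tau},\qquad B_{\chi'}=\sum_n\beta(n)\chi\chi'(n)n^{i\tau}.$$
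Since $M\gg X^{2/3+\eps}\ge kL$, orthogonality gives $\sum|A_{\chi'}|^2\ll M^2$. We have $|B_{\chi'}|\lesssim N/T$ unless $\chi\chi'$ is principal and $|\tau|\le T$. That happens for at most one $\chi'$, and \eqref{lowfreq} then gives $|A_{\chi'}|\lesssim M/T$. So the whole sum is $\lesssim X/T$, contradicting \eqref{structured}.
\end{proof}

\section{Decomposing the primes}

Let $\mathcal P$ be the set of primes $p\nmid a_1a_2$ that lie within a factor $X^{2\eps}$ of one of $H^{1/2}$, $X^{1/3}$ and $X^{1/2}$. Then $\mathcal P\subset[z,X^{3/5}]$, and $\sum_{p\in\mathcal P}1/p\ll\eps$ with an absolute constant. Let $S$ be the indicator function of the rough integers with no prime factor below $z$.

\begin{theorem}\label{decomp}
There is a negligible function $\Delta$ such that, for $X\le r\le2X$,
$$\ell\,1_\PP(r)=\rho(r)+\Delta(r)+O\Bigl(\eps\rho(r)+\ell S(r)\sum_{p\in\mathcal P}1_{p\mid r}\Bigr).$$
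For large $X$ the implied constant is absolute.
\end{theorem}

\begin{proof}
The combinatorics follows \cite[\S6]{dfi} and \cite[Chapter 3]{harman}. Let $\nu(r)$ be the number of primes in $[z,X^{1/2-2\eps}]$ dividing $r$. Let $\mathcal Q$ be the set of primes $p\nmid a_1a_2$ in $[z,X^{1/3}]\setminus\mathcal P$. Define
$$f_1(r)\coloneqq(1-\nu(r))S(r),\qquad f_2(r)\coloneqq\sum_{\substack{r=pm,\ p\in\mathcal Q,\ m\text{ rough}\\ m\text{ has no prime factor}\le p}}\nu(m).$$
For $r\le3X$ both functions are $O(S(r))$.

We claim that
\begin{equation}\label{identity}
1_\PP(r)=f_1(r)+f_2(r)
\end{equation}
whenever $r\in[X/2,3X]$ is squarefree, has $S(r)=1$, and has no prime factor in $\mathcal P$. This is clear if $r$ is prime. Otherwise write $r=pm$, with $p$ the least prime factor. Then $p<X^{1/2-2\eps}$, so $f_1(r)=-\nu(m)$. If $p\le X^{1/3}$, then $f_2(r)=\nu(m)$. If $p>X^{1/3}$, then $p>X^{1/3+2\eps}$. In that case $m$ is a prime exceeding $r^{1/2}$, and $\nu(m)=f_2(r)=0$. This proves \eqref{identity}.

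We next show that $f_1$ and $f_2$ are regular. Let $\Pi$ be the product of the rough primes below $z$. For rough $r$ we have $S(r)=\sum_{k\mid(r,\Pi)}\mu(k)$. The terms with $k\le X^\eps$ contribute to $f_1$ a function $\gamma*\rho$, with $\gamma$ bounded and supported on rough $d\le X^{1/2-\eps}$. This is regular by Proposition \ref{typeI}.

If $k>X^\eps$, list its prime factors in increasing order, and write $k=k_1pk_2$ with $k_1\le X^\eps<k_1p$. After summing over $k_2$, the rest of $f_1$ is
\begin{equation}\label{rest}
\sum_{\substack{r=k_1pm,\ m\text{ rough}\\ m\text{ has no prime factor in }(p,z)}}\mu(k_1p)(1-\nu(m)).
\end{equation}
Here $k_1p\mid\Pi$, $k_1\le X^\eps<k_1p$, and $p$ is the largest prime factor of $k_1p$. We treat \eqref{rest} and $f_2$ together, taking $k_1=1$ for the latter.

Fix a large $B$, and divide the range of $p$ into intervals $I=(y,y(1+\ell^{-B})]$. In the condition on the prime factors of $m$, replace $p$ by $y$. This affects only those $m$ with a prime factor in $I$. Since $\sum_{p'\in I}1/p'\ll\ell^{-B}$, the error in \eqref{l1flat} is $O(\ell^{3-B})$.

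Now split $m$ and $n=k_1p$ into dyadic ranges. Only products of size $\asymp X$ matter. We obtain $\lesssim1$ convolutions $\alpha*\beta$ of bounded sequences supported on rough integers. In each one $N$ is admissible, because either $X^\eps<n\le X^\eps z$ or $n\in\mathcal Q$.

Each $\beta$ is oscillatory. Indeed, for a given $k_1$, the variable $p$ runs over the primes in at most two subintervals of $[w,2N/k_1]$, with $O(\ell)$ divisors of $a_1a_2$ omitted. We apply Lemma \ref{primesum} and sum over $k_1$. By Proposition \ref{typeII} all the convolutions are regular. As $B$ was arbitrary, $f\coloneqq f_1+f_2$ is regular.

By \eqref{identity}, on $[X/2,3X]$ we have
$$1_\PP(r)=f(r)+f_0(r)+O\Bigl(S(r)\sum_{p\in\mathcal P}1_{p\mid r}\Bigr).$$
The bounded function $f_0$ accounts for the non-squarefree $r$ with $S(r)=1$, and for primes dividing $a_1a_2$. It is supported on $O(X/z)$ integers, and so is negligible.

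Take local means at $r\in[X,2X]$. The prime number theorem with its classical error term gives $\Psi_{1_\PP}(r)=(1+o(1))/\ell$. For $p\in\mathcal P$, the upper bound sieve shows that the local mean of $S\cdot1_{p\Z}$ is $O(1/(p\ell))$. Therefore $\ell f^\flat=(1+O(\eps))\rho$ on $[X,2X]$. The theorem follows with $\Delta=\ell(f-f^\flat+f_0)$.
\end{proof}

\section{Counting the solutions}\label{count-sec}

We use the following sieve estimates, which are proved in Appendix \ref{app}.

\begin{lemma}\label{sieve}
Let $\Omega\subset\Z^2$ be any box with sides $\asymp P_1,P_2$. Let $\Omega^*$ be the set of $b\in\Omega$ such that $b_1b_2\psi(b)$ has no prime factor below $z$. For large $X$, with absolute implied constants,
\begin{gather}
\sum_{b\in\Omega}\rho(b_1)\rho(b_2)\rho(\psi(b))=(1+o(1))\Sg|\Omega|,\label{s1}\\
|\Omega^*|\ll\Sg|\Omega|/\ell^3,\label{s2}\\
\sum_{p\in\mathcal P}|\{b\in\Omega^*:p\mid\psi(b)\}|\ll\eps\,\Sg|\Omega|/\ell^3.\label{s3}
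\end{gather}
\end{lemma}

Let $\Omega$ be as in Section \ref{cut-sec}, with $b_i\asymp P_i$ on $\Omega$. We first show that
\begin{equation}\label{twoprimes}
\sum_{b\in\Omega}\Lambda'(b_1)\Lambda'(b_2)\rho(\psi(b))=(1+o(1))\Sg|\Omega|.
\end{equation}
By \eqref{s1} and symmetry, it suffices to prove that
$$\sum_{b\in\Omega}(\Lambda'-\rho)(b_1)v(b_2)\rho(\psi(b))=o(|\Omega|)$$
whenever $|v|\lesssim1$. Take $\theta^+$ for the set of all primes below $w$. By \eqref{l1} and \eqref{fl}, we may replace $\rho(\psi(b))$ by $\frac W{\phi(W)}\theta^+(\psi(b))$.

Write each sieve modulus as $k=k_1k_2$ with $k_1=(k,a_1)$. The condition $k\mid\psi(b)$ puts $b_2$ in one class modulo $k_1$. Given $b_2$, it puts $b_1$ in one class modulo $k_2$. So the sum is
$$\lesssim\sum_{k_1\le X^{\eps/2}}\frac{P_2}{k_1}\sum_{\substack{k_2\le X^{\eps/2}\\ k_2\mid\prod_{p<w}p}}\max_a\Bigl|\sum_{\substack{b_1\in I_1\\ b_1\equiv a\ (\mathrm{mod}\ k_2)}}(\Lambda'-\rho)(b_1)\Bigr|.$$
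This is $O_A(|\Omega|\ell^{-A})$, by the Bombieri--Vinogradov theorem for $\Lambda'$ and the fundamental lemma for $\rho$. Thus \eqref{twoprimes} holds.

Now multiply the identity of Theorem \ref{decomp}, at $r=\psi(b)$, by $\Lambda'(b_1)\Lambda'(b_2)$, and sum over $\Omega$. The term $\Delta$ contributes $O(\ell^2\|\Delta\|_\Box|\Omega|)=o(|\Omega|)$. By \eqref{twoprimes} and \eqref{s3}, the error term contributes $O(\eps\Sg|\Omega|)$. Since $\log\psi(b)=\ell+O(1)$ and $\eps$ is arbitrary,
\begin{equation}\label{box}
\sum_{b\in\Omega}\Lambda'(b_1)\Lambda'(b_2)\Lambda'(\psi(b))=(1+o(1))\Sg|\Omega|.
\end{equation}

Finally, let $X$ and $K$ be as in Theorem \ref{main}. Fix a large integer $C$, and divide $[0,P_1]\times[0,P_2]$ into $C^2$ congruent boxes. On each box $\psi$ varies by at most $X/C$. Call a box \emph{bad} if it meets a coordinate axis, the boundary of $K$, or the strip $|\psi|\le X/C$. There are $O(C)$ bad boxes.

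The points at which one of $b_1,b_2,\psi(b)$ is a prime below $z$ contribute $o(P_1P_2)$. So by \eqref{s2}, the bad boxes contribute $O(\Sg P_1P_2/C)$. Every other box that meets $K$ lies inside $K$, and $\psi$ maps it into $[X',2X']$ for some $X'\asymp_CX$. To such a box we apply \eqref{box} with $X'$ in place of $X$. Summing over the boxes and letting $C\to\infty$ proves Theorem \ref{main}.

\appendix

\section{The sieve estimates}\label{app}

We prove Lemma \ref{sieve}. For squarefree $k$, the condition $k\mid b_1b_2\psi(b)$ defines at most $k^2$ residue classes of $b$ modulo $k$. Their density is multiplicative in $k$, and at a prime $p$ it equals
$$1-\beta_p(1-1/p)^3.$$
This is at most $3/p$, and it is bounded away from $1$. Each class contains $|\Omega|/k^2+O(P_1+P_2)$ points of $\Omega$. So we have a sieve problem of dimension $3$ with level $X^{1/100}$.

The fundamental lemma gives \eqref{s1}. Here we use that the $O(\ell)$ primes $p\ge w$ dividing $a_1a_2$ affect a proportion $O(\ell/w)$ of $\Omega$, and that $\prod_{p<w}\beta_p=(1+o(1))\Sg$. The upper bound sieve gives \eqref{s2}.

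For \eqref{s3} we apply the same upper bound sieve to the points with $p\mid\psi(b)$, for each $p\in\mathcal P$. The main terms are those of \eqref{s2} multiplied by $1/p$, and their sum is acceptable.

To bound the extra remainders, fix a class modulo $k\le X^{1/100}$ and detect $p\mid\psi(b)$ with additive characters. Since $p\nmid ka_1a_2$, the non-zero frequencies contribute in total
$$\ll\sum_{p\in\mathcal P}\frac1p\sum_{\substack{0<|h_1|,|h_2|<p/2\\ p\mid a_2h_1-a_1h_2}}\min\Bigl(P_1,\frac p{|h_1|}\Bigr)\min\Bigl(P_2,\frac p{|h_2|}\Bigr).$$
If $a_2h_1\ne a_1h_2$, only $O(1)$ primes $p\ge z$ divide the difference. These terms contribute $O(X^{3/5}\ell^2)$. Otherwise $(h_1,h_2)=t(a_1,a_2)$ for an integer $t\ne0$. The summand, including the factor $1/p$, is then
$$\ll\frac1{|t|}\min\Bigl(\frac{P_1}{|a_2|},\frac{P_2}{|a_1|}\Bigr)\ll\frac{P_1P_2}{|t|X}.$$
Since $p\le X^{3/5}$ and $X\ll P_1P_2$, the whole expression is $O(P_1P_2X^{-2/5}\ell^2)$. Summing over $k$ and the classes costs a factor at most $X^{3/100}$. The total is $o(|\Omega|/\ell^3)$, which proves \eqref{s3}.

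\end{document}
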